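\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\MM{\mathbb M}
\def\TT{\mathbb T}
\def\OO{\mathcal O}
\def\DD{\mathcal D}
\def\PP{\mathcal P}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\bb{\mathfrak b}
\def\lag{\mathfrak l}
\def\Ad{\operatorname{Ad}}

\begin{document}

\title[Transport matrices and generalized cluster algebras]{Darboux coordinates and generalized cluster algebras for transport matrices with arbitrary Belavin--Drinfeld data}
\author{Claude}
\date{Autonomous unpublished manuscript}

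\begin{abstract}
We consider the Fock--Rosly algebra of transport matrices on a bordered surface, for any simply connected simple group and with any Belavin--Drinfeld $r$-matrix at each marked point. Composing the Belavin--Drinfeld isometries around the boundary singles out periodic subdiagrams of the Dynkin diagram. If none of them returns reversed, we construct Darboux coordinates and prove that they form a seed of a regular complete generalized cluster structure. Otherwise no open torus carries Darboux coordinates. An ordinary cluster structure exists exactly when there are no periodic subdiagrams. For the disk with two marked points, this determines all the data for which the Gekhtman--Shapiro--Vainshtein conjecture holds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transport matrices and Darboux coordinates}

Let $G$ be a simply connected simple complex group. Let $\Sigma$ be a connected compact oriented surface with a set $\MM$ of at least two marked boundary points, at least one on every boundary circle. A point of
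$$
X=\operatorname{Hom}\bigl(\pi_1(\Sigma,\MM),G\bigr)\simeq G^{|\MM|-\chi(\Sigma)}
$$
assigns a \emph{transport matrix} to each path joining marked points. Fock and Rosly \cite{FR} defined a Poisson bracket on $X$ for any choice of classical $r$-matrices $r_v$, $v\in\MM$, with a common nondegenerate symmetric part.

For $G=SL_n$ and the standard $r$-matrix, Chekhov and Shapiro \cite{CS20} derived this bracket and its quantization from the Fock--Goncharov variables \cite{FG,GS}. From transport matrices they then obtained Darboux coordinates for Bondal's space $\mathcal A_n$ of unipotent triangular bilinear forms. As in their paper, \emph{Darboux} means log-canonical: $\{x_i,x_j\}=\omega_{ij}x_ix_j$ with $\omega_{ij}\in\C$. A \emph{Darboux torus} is a Zariski open subset isomorphic to $(\C^*)^N$ whose coordinates are log-canonical.

Our {\bf first problem} is to find all $G$, $\Sigma$, and $r_v$ for which $X$ has a Darboux torus.

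\subsection{Belavin--Drinfeld triples and cluster structures}

By \cite{BD}, an $r$-matrix is determined up to conjugation by its Cartan part and a \emph{triple} $\gamma:\Gamma_1\to\Gamma_2$. Here $\gamma$ is an isometry between two subsets of the set $\Pi$ of simple roots, and it is nilpotent: its iterates take every root out of $\Gamma_1$.

For the disk with two marked points, $X$ is the group $G$ with the bracket defined by a pair $r,r'$, which is Poisson--Lie if $r=r'$. Gekhtman, Shapiro, and Vainshtein conjectured that every such bracket is compatible with a regular complete, possibly generalized, cluster structure on $G$ \cite{GSV12,GSVpl,GSVun}. They proved this for \emph{aperiodic} pairs in $SL_n$ \cite{GSVpl,GSVun}. Eisner and Stella \cite{ES} construct seeds for aperiodic pairs in any type and treat $Sp_{2n}$. Periodic pairs were expected to require the generalized exchange relations of \cite{CS14}, and the published constructions concern particular data of type $A$ \cite{GSVst,GSV26}. Related structures on doubles and dual groups of type $A$ are given in \cite{GSVst,Vo,GV}.

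Our {\bf second problem} is to construct compatible generalized cluster structures in the periodic case whenever they exist, and to do so on all surfaces.

\subsection{Periods and the main theorem}

Let $\gamma_v:\Gamma_{1,v}\to\Gamma_{2,v}$ be the triple at $v$. Let $v^+$ and $v^-$ be the two neighbors of $v$ on its boundary circle, labeled as in Sec.~\ref{ss:bracket}; they may equal $v$. The \emph{root graph} has vertex set $\MM\times\Pi$ and arrows
$$
(v,\alpha)\longrightarrow(v^-,\gamma_v\alpha),\qquad\alpha\in\Gamma_{1,v}.
$$
Its components are chains and cycles. Let $S_v$ be the set of $\alpha$ such that $(v,\alpha)$ lies on a cycle, so that $\gamma_v(S_v)=S_{v^-}$.

\begin{definition}
The arrows permute the pairs $(v,C)$, where $C$ is a connected component of the Dynkin diagram of $S_v$. An orbit of this permutation is a \emph{period}. It is \emph{reversing} if the first return map $C\to C$ is not the identity.
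\end{definition}

Every such $C$ has type $A_{k-1}$ for some $k\ge2$, because $\gamma_v$ would fix a branching node or a multiple edge of $C$. For a reversing period, $k\ge3$.

\begin{theorem}\label{th:main}
The following conditions are equivalent:
\begin{itemize}
\item[(a)] there is no reversing period;
\item[(b)] $X$ has a Darboux torus;
\item[(c)] $X$ has a regular complete generalized cluster structure compatible with the bracket.
\end{itemize}
When they hold, the structure can be chosen to depend only on the triples. Its frozen variables are labeled by the components of the root graph. Every period of type $A_{k-1}$ contributes one exchange relation of degree $k$, and all other exchange relations are binomial.

A regular complete compatible \emph{ordinary} cluster structure exists if and only if there are no periods.
\end{theorem}

The cluster terminology is recalled in Sec.~\ref{ss:seeds}. For the disk with two marked points we obtain the following answer to the conjecture. Put $\alpha^*=-w_0\alpha$.

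\begin{corollary}\label{cor:GSV}
Let $r,r'$ have triples $\gamma,\gamma'$, and let $\tau=*\circ\gamma'^{-1}\circ*\circ\gamma$, a partial map of $\Pi$. The Gekhtman--Shapiro--Vainshtein conjecture holds for $(G,r,r')$ if and only if no power of $\tau$ reverses a connected component of the set of $\tau$-periodic roots.
\end{corollary}

\begin{example}
Let $r=r'$. For $SL_6$ and $\gamma:(\alpha_1,\alpha_5)\mapsto(\alpha_2,\alpha_4)$ we have two periods of type $A_1$, hence two quadratic exchange relations. For $SL_{10}$ and $\gamma:(\alpha_1,\alpha_2,\alpha_8,\alpha_9)\mapsto(\alpha_3,\alpha_4,\alpha_6,\alpha_7)$ we obtain two cubic relations. If we interchange $\alpha_6$ and $\alpha_7$ in the last formula, then $\tau$ interchanges $\alpha_1$ and $\alpha_2$, and there is no Darboux torus.
\end{example}

The monodromy along a reversing period is a bilinear form $\A$, defined up to $\A\mapsto B\A B^{\rm T}$ and scaling. The obstruction therefore applies to the setting of \cite{CS20} as well.

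\begin{corollary}\label{cor:An}
For odd $n\ge3$, the Poisson variety $\mathcal A_n$ has no Darboux torus.
\end{corollary}

Thus the coordinates of \cite{CS20}, which are multivalued functions of $\A$, cannot be replaced by a Darboux torus in $\mathcal A_n$ itself.

We proceed as follows.

In Sec.~\ref{s:transport}, we compare the bracket with the standard one, extending a Poisson map of \cite{GSVun} to surfaces.

In Sec.~\ref{s:Casimirs}, we find the frozen variables, the monodromies of periods, and the Casimirs.

In Sec.~\ref{s:Darboux}, we construct an open torus. A valuation argument shows that it is a Darboux torus, so that no brackets of coordinates need to be computed.

In Sec.~\ref{s:exchange}, we show that exchange relations are forced on a Darboux torus (Proposition~\ref{pr:exchange}) and prove (a)$\Rightarrow$(c). The implication (c)$\Rightarrow$(b) follows by inverting the variables of one seed.

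In Sec.~\ref{s:forms}, we prove (b)$\Rightarrow$(a) and the statement on ordinary cluster structures.

\section{Poisson algebras of transport matrices}\label{s:transport}

\subsection{The Fock--Rosly bracket}\label{ss:bracket}

Fix opposite Borel subgroups $B_\pm=TN_\pm$, Chevalley generators, and a lift $\bar w_0$ of $w_0$. Using the invariant form $\langle\cdot,\cdot\rangle$ on $\g$, we encode an $r$-matrix by operators $R_\pm$ with $R_+-R_-=1$ and $R_+^*=-R_-$. Equivalently, we use the subalgebra $\{(R_+\eta,R_-\eta)\}\subset\g\oplus\g$, which is Lagrangian for the difference of the two forms. We denote it by $\lag_v$ for $r_v$ and put $\lag=\bigoplus_v\lag_v$.

Choose a spine of $\Sigma$, that is, a fat graph whose one-valent vertices are the marked points. For a half-edge $i$ with opposite half-edge $\bar\imath$, let $g_i=g_{\bar\imath}^{-1}$ be the transport along the edge towards $i$. Then $X$ is the space of all $g_i$ modulo gauge transformations at the inner vertices. The gauge group $G^\MM$ of the marked points acts on $X$.

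A covector on $X$ is a collection of gradients $\eta_i\in\g$ with respect to left multiplication of $g_i$. They satisfy $\eta_ig_i+g_i\eta_{\bar\imath}=0$ and sum to zero at each inner vertex. Write $\eta_v$ for the gradient at a marked point $v$. Place an element $\zeta\in\g$ in every corner of the graph, a marked point having two corners, so that the elements $\zeta_i^\pm$ on the two sides of $i$ satisfy
$$
\zeta_i^+-\zeta_i^-=\eta_i,\qquad\text{and}\qquad\zeta_v^\pm=R_{v,\pm}\eta_v\ \text{ for }v\in\MM.
$$
The bracket of \cite{FR}, which does not depend on the spine, assigns to this covector the Hamiltonian vector
\begin{equation}\label{eq:FR}
\delta g_i=\zeta_i^+g_i-g_i\zeta_{\bar\imath}^- .
\end{equation}

For a single edge with operators $R_\pm$ and $-R'_\mp$ at its ends, we get $\delta g\,g^{-1}=(R_+-\Ad_gR'_+\Ad_g^{-1})\eta$. Up to sign this is the bracket on $G$ defined by $r,r'$. After conjugation by $\bar w_0$, the triple at the second end is $*\gamma'^{-1}*$. So Corollary~\ref{cor:GSV} follows from Theorem~\ref{th:main}.

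Let $d_v$ be the transport to $v$ along the boundary arc on the $+$ side of $v$. This arc starts at $v^+$. Put $\mu=(d_v):X\to\DD=G^\MM$, and let $(G\times G)^\MM$ act on $\DD$ by
$$
d_v\mapsto q_{v,1}\,d_v\,q_{v^+,2}^{-1}.
$$

\begin{lemma}\label{lm:moment}
A Hamiltonian vector satisfies
\begin{equation}\label{eq:moment}
\delta d_v=(R_{v,+}\eta_v)\,d_v-d_v\,(R_{v^+,-}\eta_{v^+}).
\end{equation}
Conversely, a tangent vector at $x$ whose image lies in $\lag\cdot\mu(x)$ is Hamiltonian.
\end{lemma}

\begin{proof}
Formula \eqref{eq:FR} telescopes along a boundary arc. Conversely, suppose that $\delta d_v=\zeta_v^+d_v-d_v\zeta_{v^+}^-$ with $(\zeta_v^+,\zeta_v^-)\in\lag_v$. Each side of each edge lies on exactly one arc, and we solve \eqref{eq:FR} for the remaining $\zeta$ successively along the arcs. Comparing the two sides of each edge shows that the differences $\zeta_i^+-\zeta_i^-$ form a covector.
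\end{proof}

\subsection{The groups of a triple}

We omit the index $v$ for a moment. Let $L_1U_1\supset B_+$ and $L_2U_2\supset B_-$ be the parabolic subgroups of types $\Gamma_1$ and $\Gamma_2$. The triple defines an isomorphism $\gamma:G_1\to G_2$ of the derived groups of $L_1$ and $L_2$. Put
$$
Q^0=\{(u_1a,\,u_2\gamma(a)):\ u_i\in U_i,\ a\in G_1\},\qquad Q=Q^0\cdot\bigl(Z(L_1)^\circ\times Z(L_2)^\circ\bigr).
$$
The Belavin--Drinfeld theorem says that, after a gauge transformation, $\lag=\operatorname{Lie}Q^0+\lag_0$, where $\lag_0\subset\mathfrak t\oplus\mathfrak t$ is a Lagrangian complement to the diagonal. The subalgebra $\lag^s=(\n_+\oplus\n_-)+\lag_0$ defines a \emph{standard} $r$-matrix $R^s_\pm$, whose triple is empty.

Let $H$ be the identity component of $\{t\in T:\alpha(t)=(\gamma\alpha)(t),\ \alpha\in\Gamma_1\}$. The whole of this group is $H\cdot Z(G)$, because the elements $\alpha-\gamma\alpha$ are part of a basis of the root lattice. With $G$ embedded diagonally, $\operatorname{Lie}Q=\lag\oplus\operatorname{Lie}H$.

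Let $V_\alpha$ be the irreducible $G$-module with lowest weight $-\omega_\alpha$, with lowest vector $u_\alpha$ and dual weight covector $u_\alpha^*$. For $\alpha\in\Gamma_1$ define $\iota:V_\alpha\to V_{\gamma\alpha}$ by identifying the $U_1$-coinvariants of $V_\alpha$ with the $U_2$-invariants of $V_{\gamma\alpha}$. Then
\begin{equation}\label{eq:iota}
\iota u_\alpha=u_{\gamma\alpha},\qquad u^*_{\gamma\alpha}\iota=u_\alpha^*,\qquad\iota q_1=q_2\iota\quad(q\in Q^0).
\end{equation}
For $q\in Q$ the last relation holds up to a scalar. If $(g,g)\in Q$, then $g$ fixes the lines $\C u_\alpha$, $\alpha\notin\Gamma_2$, and $\C u_\alpha^*$, $\alpha\notin\Gamma_1$. By \eqref{eq:iota} and nilpotency it fixes these lines for all $\alpha$. Hence $g\in T$, and
\begin{equation}\label{eq:QG}
H\subset Q\cap G\subset H\cdot Z(G).
\end{equation}

Let $\hat\gamma:N_+\to N_+$ be the projection to $N_+\cap G_1$ followed by $\gamma$. It is a nilpotent endomorphism. The map
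\begin{equation}\label{eq:Lang}
a\mapsto b=a^{-1}\hat\gamma(a)
\end{equation}
is an automorphism of the variety $N_+$, since $a^{-1}=b\,\hat\gamma(b)\,\hat\gamma^2(b)\cdots$.

From now on $Q^0$, $Q$, and $H$ denote the products over all $v$, and $Z_G=Z(G)^\MM$. The groups $H$ and $Z_G$ act on $X$ by Poisson automorphisms.

\begin{remark}\label{rm:torus}
At the points of $X$ with all transports in $T$, the collection $(d_v)$ takes all values with $\prod d_v=1$. Suppose that $\beta_v\in\operatorname{span}\Gamma_{1,v}$ and $\gamma_v\beta_v=\beta_{v^-}$ for all $v$. If the character $\prod\beta_v(d_v)$ is constant on these points, then all $\beta_v$ are equal. They are then fixed by $\gamma_v$, so they vanish.
\end{remark}

\subsection{Comparison with the standard bracket}

Let $X^s$ be $X$ with the bracket defined by the $\lag_v^s$. The next lemma is the amalgamation of triangles \cite{FG,GS,CS20}, written in terms of \eqref{eq:FR}.

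\begin{lemma}\label{lm:standard}
The field $\C(X^s)$ is generated by algebraically independent log-canonical eigenfunctions of $T^\MM$.
\end{lemma}

\begin{proof}
Add a marked point inside each boundary arc, take a spine with three-valent inner vertices, and cut it into tripods. Put standard $r$-matrices at all new ends. Across a cut, identify the frames by $\bar w_0$, and choose the two subalgebras $\lag^s$ to correspond under this identification and the exchange of sides. By \eqref{eq:FR}, gluing the tripods and forgetting the added points is a Poisson map to $X^s$.

For one tripod we have $d_1d_2d_3=1$. The locus where all $d_a\in B_+\bar w_0$ is Poisson by \eqref{eq:moment}. On it, $d_1$ has the standard bracket of a Borel subgroup up to a Cartan term, so its factorization parameters are log-canonical \cite{KZ}. By Gauss decomposition, these parameters and the diagonal part of $d_2$ are rational coordinates on the locus. By \eqref{eq:moment}, logarithms of characters of this diagonal part generate torus flows. So all these coordinates are log-canonical.

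Given $x\in X$, transport the flags $B_\pm$ from each old marked point along the arcs on its $\pm$ sides. Each side of each edge then carries a flag. A preimage of $x$ in the product of the loci is a choice of frames at the new ends in which the two flags become $B_+,B_-$. Such frames exist for $x$ in a nonempty open set, and they form one orbit of a torus. Hence $\C(X^s)$ is generated by the invariant monomials in the coordinates.
\end{proof}

For generic $u\in X^s$ write $d_vB_-=x_vB_-$ with $x_v\in N_+$. Define $n_v\in N_+$ by $n_v=\hat\gamma_v(n_vx_v)$, using \eqref{eq:Lang}, and put $h(u)=(n_v)\cdot u$. For $X=G$, a Poisson map of this form was found in \cite{GSVun}.

\begin{proposition}\label{pr:h}
The rational map $h:X^s\dashrightarrow X$ is Poisson, $H$-equivariant, and dominant.
\end{proposition}

\begin{proof}
Equivariance holds because $H_v$ commutes with $\hat\gamma_v$. Fix $v$ and put $F=d_vB_-$, $\n_F=\Ad_{d_v}\n_-$, $n=n_v$, $x=x_v$. If $F$ is moved by $\xi\in\g$, write $n^{-1}\delta n=\Theta\xi$. Then $\Theta$ takes values in $\n_+$ and $\Theta^*$ in $\n_F$.

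Take a covector at $h(u)$ and move it to $u$ by the constant gauge transformation $(n_v)^{-1}$. Call the result $\varphi$, with gradients $\xi_v$. The pullback by $h$ is $\varphi+\sum\varphi_v$, where $\varphi_v$ is the pullback by $u\mapsto F$ of the covector $\Theta^*\xi_v$.

By \eqref{eq:moment}, a standard Hamiltonian vector moves $F$ by $R_+^s\eta_v$. By skew-symmetry, the Hamiltonian vector of $\varphi_v$ is the gauge transformation $R^s_-\Theta^*\xi_v$ at $v$. The covector $\varphi_v$ contributes $\Theta^*\xi_v$ to the gradient at $v$. It contributes an element of $\n_-$ at $v^+$, and this is killed by $R_+^s$. Hence the pushed-forward bracket is given by \eqref{eq:FR} with $R^s_+$ replaced at each $v$ by
$$
L=R_+^s+R_-^s\Theta^*+\Theta R_+^s(1+\Theta^*).
$$
We must show that $(L\xi,L\xi-\xi)$ lies in $\lag^n=\Ad_{(n,n)}^{-1}\lag_v$. Since $(nx,n)\in Q_v^0$, we have $\lag^n=\Ad_{(x,1)}\lag_v$. So $\lag^n$ is the sum of its intersections with $\bb_+\oplus\bb_+$ and with $\n_F\oplus\n_-$, and there are two cases.

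Let $\xi\in\bb_+$, $a=R_+^s\xi$, and $b=R_-^s\xi\in\mathfrak t$. Then $\Theta^*\xi=0$, and our pair is $(a+\Theta a,b+\Theta a)$. By the definition of $\Theta$, its conjugate by $n$ is tangent at $(nF,nB_-)$ to the graph $\{(yB_-,\hat\gamma(y)B_-):y\in N_+\}$. So is the element of $\lag_v\cap(\bb_+\oplus\bb_+)$ with the same first component and the same Cartan part. Their difference lies in $0\oplus\n_+$ and is tangent to the graph, so it vanishes.

Let $(y_1,y_2)\in\lag^n\cap(\n_F\oplus\n_-)$ and $\xi=y_1-y_2$. For $a\in\n_+$ we have just seen that $(a+\Theta a,\Theta a)\in\lag^n$. Isotropy gives $\langle y_1+\Theta^*\xi,a\rangle=0$, so $\Theta^*\xi=-y_1$. Since $R_+^sy_2=0$, we get $L\xi=y_1$, as required.

Finally, let $u$ have all transports in $T$. Then $n_v=1$, and $\Theta=(1-\hat\gamma_v)^{-1}\hat\gamma_v$ on $\n_+$. The kernel of $dh$ consists of gauge transformations $\xi_v\in\n_+$ with $\xi_v=\hat\gamma_v\Ad_{d_v}\xi_{v^+}$. This operator partially permutes the root spaces, and its multiplier around each cycle is nonconstant by Remark~\ref{rm:torus}. So $dh$ is invertible at a generic such $u$.
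\end{proof}

\section{Casimirs and monodromies}\label{s:Casimirs}

A prime divisor is \emph{Poisson} if all Hamiltonian vectors are tangent to it. We often use the following observation: if $\{\log\varphi,\cdot\}$ is regular along a component of the divisor of $\varphi$, then that component is Poisson.

\subsection{Invariants of the boundary transports}

Put $Q^{(v)}=\prod_{w\ne v}Q_w$.

\begin{lemma}\label{lm:pullback}
The map $Q^{(v)}\times X\to\DD$, $(q,x)\mapsto q\mu(x)$, is smooth. Let $Y\subset\DD$ be an irreducible, locally closed, $Q^{(v)}$-stable hypersurface. Then $\mu^{-1}(Y)$ is reduced, each of its components sweeps out a dense subset of $Y$ under $Q^{(v)}$, and any two components differ by an element of $Z_G$.
\end{lemma}

\begin{proof}
The map factors as
$$
(q,x)\mapsto\bigl((k_w),x'\bigr)=\bigl((q_{w,1}q_{w,2}^{-1}),\,(q_{w,2})\cdot x\bigr)\mapsto\bigl(k_wd_w(x')\bigr),\qquad k_v=1.
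$$
The first arrow is a torsor under $\prod_{w\ne v}(Q_w\cap G)$ over an open subset of $G^{\MM\setminus v}\times X$. Since $|\MM|\ge2$, the arc of $d_v$ is part of a free generating set of the groupoid. So the second arrow is a trivial fibration whose fiber is a power of $G$. Now use \eqref{eq:QG}.
\end{proof}

Put the operator $d_v$ on $V_\alpha$ at the vertex $(v,\alpha)$ of the root graph, and the operator $\iota$ on each arrow. Multiplying along a chain or around a cycle, we obtain the functions
$$
f=u_\beta^*\bigl(\cdots d_{v^-}\,\iota\,d_v\,u_\alpha\bigr),\qquad c=\operatorname{tr}\bigl(\iota\cdots d_{v^-}\,\iota\,d_v\bigr).
$$
By \eqref{eq:iota} they are $Q^0$-invariant and $Q$-semi-invariant. We use the same letters for their pullbacks to $X$. Let $s$ be the number of cycles.

\begin{lemma}\label{lm:invariants}
The functions $f$ and $c$ freely generate $\OO(\DD)^{Q^0}$.
\end{lemma}

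\begin{proof}
By the Peter--Weyl theorem, this ring is the sum over dominant weights $\lambda=(\lambda_v)$ of the spaces $\bigotimes_v\operatorname{Hom}_{Q_v^0}(V_{\lambda_v},V_{\lambda_{v^-}})$, where $V_{\lambda_v}$ has lowest weight $-\lambda_v$. An intertwiner maps the $U_1$-coinvariants to the $U_2$-invariants, and both are irreducible. So the space is one-dimensional if $\langle\lambda_v,\alpha^\vee\rangle$ is constant on each component of the root graph, and zero otherwise.

Take the monomial in $f,c$ with these constants as exponents. It is built from intertwiners between tensor products of the $V_\alpha$ that take lowest vectors to lowest vectors. Hence it has a nonzero component of type $\lambda$, and its other components have smaller type. So the monomials form a basis.
\end{proof}

The group $Q^0$ is connected and has no characters. Therefore factors of invariants are invariant, and every $Q$-stable hypersurface in $\DD$ is defined by a semi-invariant polynomial in $f,c$.

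\subsection{Monodromies}

The following description of generic orbits is of the kind used for symplectic leaves in \cite{Ya,LY}. Let $\PP_v\supset B_-$ be the parabolic subgroup of type $S_v$, and put $\DD^\circ=Q^0\cdot\prod_v\PP_v$. For $q\in Q_v^0$, the inclusion $q_1\in\PP_v$ implies $q_2\in\PP_{v^-}$. We thus have a map $\gamma_v:q_1\PP_v\mapsto q_2\PP_{v^-}$, defined on an open subset of $G/\PP_v$. A point $d$ belongs to $\DD^\circ$ exactly when there are flags $F_v$ in these open subsets such that
\begin{equation}\label{eq:flags}
F_{v^-}=d_{v^-}\,\gamma_v(F_v)\quad\text{for all }v.
\end{equation}

\begin{lemma}\label{lm:flags}
The flags $F_v$ are unique. The set $\DD^\circ$ is open and $Q$-stable, and the $F_v$ are regular on it.
\end{lemma}

\begin{proof}
The flag $F_v=q_1\PP_v$ is determined by the lines $F_{v,\alpha}=\C q_1u_\alpha$, $\alpha\notin S_v$. By \eqref{eq:flags}, the line $F_{v^-,\beta}$ equals $\C d_{v^-}u_\beta$ if $\beta\notin\Gamma_{2,v}$, and it equals $d_{v^-}\iota F_{v,\alpha}$ if $\beta=\gamma_v\alpha$. This determines all the lines along the chains. The variety of pairs $(d,F)$ satisfying \eqref{eq:flags} is smooth of dimension $\dim\DD$. Its injective projection to $\DD$ is therefore an open embedding. Finally, $Q$ is generated by $Q^0$ and a torus preserving $\prod\PP_v$.
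\end{proof}

Put $X^\circ=\mu^{-1}(\DD^\circ)$. Its complement is stable under Hamiltonian flows by \eqref{eq:moment}.

Write $d=q\cdot(p_v)$ with $p_v\in\PP_v$. The maps $\Ad p_{v^-}\circ\gamma_v$ are isomorphisms between the adjoint Levi quotients of $\PP_v$ and $\PP_{v^-}$. Choose a pair $(v,C)$ in each period and compose these maps until $C$ returns. We obtain the \emph{monodromy} $M_C$, which lies in a fixed component $\operatorname{Aut}_C$ of $\operatorname{Aut}(PGL_k)$. This is the outer component exactly when the period is reversing. A change of the frame $q_{v,1}$ of $F_v$ conjugates $M_C$.

\begin{lemma}\label{lm:monodromy}
{\rm(i)} The map $(F_v,M_C):X^\circ\to G\times_{\PP_v}\operatorname{Aut}_C$ is smooth. So is the map to $\prod_C\operatorname{Aut}_C$ from the bundle of frames over $X^\circ$, with one frame for each period.

{\rm(ii)} The functions $f$ do not vanish on $X^\circ$. For a nonreversing period, its $k-1$ functions $c$ agree up to invertible factors with $\sigma_a(M)=\operatorname{tr}\Lambda^aM$, $0<a<k$, where $M$ is a local lift of $M_C$ to $GL_k$.
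\end{lemma}

\begin{proof}
(i) The corresponding maps for $\DD^\circ$ are smooth, as one sees in the variables $(q,p)$. The first is $Q^{(v)}$-invariant, and the second is $Q$-invariant up to a change of frames. Apply Lemma~\ref{lm:pullback}.

(ii) We may take $d=(p_v)$. For $\alpha\notin S_v$ the vector $u_\alpha$ is an eigenvector of $\PP_v$, so $f\ne0$. For $\alpha\in S_v$, filter $V_\alpha$ by the number of simple roots outside $S_v$ that are added to the lowest weight. The product around the cycle preserves this filtration. On the higher graded pieces it is nilpotent, because it moves those roots along chains. The lowest piece is an exterior power of $\C^k$, and on it the product is invertible and implements $M_C$.
\end{proof}

\subsection{Casimirs}

Let $\Lambda_0$ be the lattice of $Q$-invariant Laurent monomials in $f,c$, and let $K\subset\C(X)$ be the field they generate.

\begin{lemma}\label{lm:Casimirs}
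{\rm(i)} The $H$-stable Poisson prime divisors of $X$ are the components of the sets $\mu^{-1}(Y)$, where $Y$ is a $Q$-stable hypersurface.

{\rm(ii)} A monomial in $f,c$ is an $H$-invariant Casimir if and only if it is $Q$-invariant. No nontrivial monomial in the $f$ alone is $Q$-invariant. Both statements also hold for complex exponents.

{\rm(iii)} The lattice $\Lambda_0$ has rank $s$, and $K$ is algebraic over its subfield generated by the class functions of the monodromies.
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lm:moment}, the Hamiltonian vectors and $\operatorname{Lie}H$ span the preimage of the tangent space to the $Q$-orbit. So if $D$ is $H$-stable and Poisson, then $Q\times D$ is a union of components of fibers of the smooth map $Q\times X\to\DD$. Its image is then a hypersurface. The converse follows from \eqref{eq:moment}.

(ii) Let $\chi$ be the weight of the monomial $m$. By \eqref{eq:moment}, $\{\log m,\cdot\}$ is, up to sign, the infinitesimal gauge transformation dual to $\chi|_{\lag}$. It vanishes only if $\chi|_\lag=0$. This proves the first claim.

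On $T^\MM\subset\DD$, a monomial in the $f$ is a character $\prod\lambda_v(d_v)$ with $\lambda_v$ orthogonal to $S_v$. Its invariance under $Q_v\cap(T\times T)$ implies that $\lambda_v\in\operatorname{span}\Gamma_{1,v}$ and $\gamma_v\lambda_v=\lambda_{v^-}$. Then $\lambda_v\in\operatorname{span}S_v$, so $\lambda_v=0$.

(iii) By (ii) the rank is at most $s$. The class functions are $Q$-invariant rational functions on $\DD$, so they lie in $K$. There are $s$ independent ones by Lemma~\ref{lm:monodromy}(i).
\end{proof}

\section{Darboux coordinates}\label{s:Darboux}

In this section and the next we assume that no period is reversing.

\subsection{An open chart}\label{ss:chart}

We use \emph{factorization tori}: a reduced word for $w$ embeds $(\C^*)^{\ell(w)}$ as an open subset of $N_+\cap B_-wB_-$, stable under conjugation by $T$ \cite{FZ}. Recall that a morphism between tori is a monomial map. Hence a nonempty irreducible fiber product of tori is a torus.

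\smallskip
{\bf Step 1.} Write $d_v=a_vt_v\bar w_0b_v^{-1}$ with $a_v,b_v\in N_+$ and $t_v\in T$. There is an open subset $N_+^\MM\times\TT_0\subset X$ on which the $a_v$ are free coordinates, while $t_v$ and $\nu_v=a_v^{-1}b_{v^-}$ are functions on the torus $\TT_0$.

This is a chart for decorated local systems \cite{FG}. To obtain it, triangulate $\Sigma$ with vertices in $\MM$ and write the transport along each edge in the same form. Every triangle gives a relation $\prod_{i=1}^3\nu_it_i\bar w_0=1$ with $\nu_i\in N_+$. Restricting $\nu_1$ to a factorization torus, we get a torus of solutions that maps onto $T^3$. Then $\TT_0$ is the fiber product of these tori over the edges. For $X=G$ we take $\TT_0=T$.

\smallskip
{\bf Step 2.} Let $w_v$ be the longest element of the Weyl group of $S_v$, and let $s_v$ range over a factorization torus for $w_0w_v$. The Bruhat decomposition of $s_v$ gives a unique $s_v'\in N_+$ such that $s_v^{-1}t_v\bar w_0s_v'$ lies in $\PP_v$ and has Levi part $\ell_v\in T\bar w_v$. Let $m_v\in N_+\cap\PP_v$ be arbitrary. By \eqref{eq:Lang}, the equation
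\begin{equation}\label{eq:chart}
\hat\gamma_v(a_vs_v)=a_v\,\nu_v\,s'_{v^-}\,m_{v^-}
\end{equation}
has a unique solution $a_v$. It says that the flags $F_v=a_vs_v\PP_v$ satisfy \eqref{eq:flags}. In the frames $a_vs_v$, the Levi part of $p_v$ is $\ell_vm_v$.

We have obtained a map $\TT_1\times\prod_v(N_+\cap\PP_v)\to X^\circ$, where $\TT_1$ is the product of $\TT_0$ and the tori of the $s_v$. It is injective by Lemma~\ref{lm:flags}, since $s_v$ is the only point of $s_v(N_+\cap\PP_v)$ in $B_-w_0w_vB_-$. The dimensions agree, so it is an isomorphism onto an open set $U_1$.

\smallskip
{\bf Step 3.} Fix a period of type $A_{k-1}$ consisting of $j$ pairs. By nilpotency, $j\ge2$. On $U_1$,
\begin{equation}\label{eq:word}
M_C=\varpi_1n_1\,\varpi_2n_2\cdots\varpi_jn_j\in PGL_k .
\end{equation}
Here the $\varpi_i$ are antidiagonal matrices depending on $\TT_1$. The $n_i$ are the components of the $m_v$ belonging to this period, so they are free variables in the group $N$ of unipotent upper triangular matrices.

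Restrict $n_1$ to a factorization torus of $N$. Then $\varpi_1n_1\varpi_2=n'\varpi'n''$ with $\varpi'$ antidiagonal, and we take $n''n_2$ as the next variable. After $j-1$ such steps, $M_C$ is $N$-conjugate to $\varpi n$, where $\varpi$ is antidiagonal and depends on the enlarged torus, and $n\in N$ is free.

Consider the matrices
\begin{equation}\label{eq:Hess}
M=\begin{pmatrix}0&B\\1&\rho\end{pmatrix}.
\end{equation}
Here $\rho\in\C^{k-1}$ is a row, and $B$ is lower triangular with nonzero minors in initial columns and consecutive rows. These $B$ form a torus $\TT_B$. The vectors $Me_1,M^2e_1,\dots$ generate the flag $\langle e_k\rangle\subset\langle e_k,e_{k-1}\rangle\subset\cdots$. Hence $e_1$ is cyclic, and distinct matrices \eqref{eq:Hess} are not $N$-conjugate in $PGL_k$.

The lower left minors of $M$ are, up to sign, those of $B$. So $M$ is $N$-conjugate to a unique $\varpi n$, and $B\mapsto\varpi$ is a surjective map of tori. Counting dimensions, we get an open embedding of $\TT_B\times\C^{k-1}$ into the space of all $\varpi n$. We restrict to its preimage.

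For any $M$ and any covector $\eta$ with $\eta(e_1)=0$,
\begin{equation}\label{eq:rankone}
\det\bigl(1+zM(1+e_1\otimes\eta)\bigr)=\det(1+zM)\,\bigl(1+z\,\eta(Me_1)-z^2\eta(M^2e_1)+\cdots\bigr).
\end{equation}
If $e_1$ is cyclic, then $\eta\mapsto(\sigma_1,\dots,\sigma_{k-1})$ is thus an affine isomorphism. For \eqref{eq:Hess}, multiplication by $1+e_1\otimes\eta$ only translates $\rho$. By Lemma~\ref{lm:monodromy}(ii), we may replace the coordinates $\rho$ by the functions $c$ of this period.

\smallskip
Doing this for all periods, we obtain an open set
$$
U\simeq\TT\times\C^s\subset U_1,
$$
where the coordinates on $\C^s$ are the $c$. All conditions imposed are stable under diagonal conjugation, so $U$ is $H$-stable. The group $Z_G$ acts on the parameters only by translations of $\TT_0$, so it acts on $\TT$ by translations.

The ring $\OO(X)$ is factorial and its units are constant. So the equations of the prime divisors in $X\setminus U$ are monomial coordinates on $\TT$, and these divisors are stable under $H$ and $Z_G$.

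Each $f$ is invertible on $U$, and it is nonconstant by Lemma~\ref{lm:Casimirs}(ii). By Lemma~\ref{lm:pullback}, the functions $f$ are distinct members of this set of coordinates. Denote the other members by $x_i$ and their divisors by $D_i$. No $D_i$ is Poisson: otherwise Lemmas~\ref{lm:Casimirs}(i) and \ref{lm:pullback} would make $x_i$ a polynomial in $f,c$.

\subsection{The chart is log-canonical}

\begin{theorem}\label{th:Darboux}
The functions $x,f,c$ are log-canonical. The field of $H$-invariant Casimirs is $K$.
\end{theorem}

\begin{proof}
The lattice $\Lambda_0$ is saturated in the lattice of monomials in $x,f,c$. Let $w_1,\dots,w_n$ be a basis of a complement, so that $\C(X)=K(w)$. The bracket is $K$-linear and preserves $K[w^{\pm1}]$. By Lemma~\ref{lm:Casimirs}(i), $\operatorname{Spec}K[w^{\pm1}]$ has no $H$-stable Poisson divisors.

An $H$-invariant Casimir is therefore an element of $K$ times a monomial. This monomial contains no $x_i$, because $D_i$ is not Poisson. It then lies in $\Lambda_0$ by Lemma~\ref{lm:Casimirs}(ii). This proves the second claim.

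By Proposition~\ref{pr:h}, $\C(X^s)$ is a finite Poisson extension of $K(w)$. Its $H$-invariant Casimirs are algebraic over $K$, since the coefficients of their minimal polynomials are again $H$-invariant Casimirs. They are generated by monomials in the coordinates of Lemma~\ref{lm:standard}. Taking complementary monomials, we obtain a transcendence basis $z_1,\dots,z_n$ over $K$ consisting of $H$-eigenfunctions, with a constant complex matrix $\Omega=(\{\log z_a,\log z_b\})$. Put $J=(\partial\log z_a/\partial\log w_i)$, the derivatives being taken over $K$. Then
\begin{equation}\label{eq:J}
\bigl(\{\log w_i,\log w_j\}\bigr)=J^{-1}\,\Omega\,(J^{\rm T})^{-1}.
\end{equation}

For $\varphi\in K[w^{\pm1}]$, the field $\{\varphi,\cdot\}$ has zero divergence with respect to $\bigwedge d\log z_a$. Its divergence with respect to $\bigwedge d\log w_i$ lies in $K[w^{\pm1}]$. So $\{\varphi,\log\det J\}\in K[w^{\pm1}]$. The same holds for the norm $\Delta\in K(w)$ of $\det J$. Thus $\Delta$ is $H$-invariant and has a Poisson divisor, and it must be an element of $K^*$ times a monomial.

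Assign rationally independent real valuations to the $w_i$. Then $K(w)$ embeds in the algebraically closed field of Hahn series in $w$ with rational exponents and coefficients in $\overline K$. Under any extension of this embedding to $\C(X^s)$, the entries of $J$ have nonnegative valuations. Their constant terms are rational numbers, namely the leading exponents of the $z_a$.

So $\Delta$ has nonnegative valuation for every choice of valuations of the $w_i$, and therefore $\Delta\in K^*$. It follows that $\det J$ always has valuation zero. By \eqref{eq:J}, the Laurent polynomial $\{\log w_i,\log w_j\}$ has nonnegative valuation for every choice, and its constant term lies in $\C$. Hence it is a complex constant.
\end{proof}

\section{Exchange relations}\label{s:exchange}

\subsection{Generalized seeds}\label{ss:seeds}

We use the generalized cluster algebras of \cite{CS14} with coefficients of geometric type. A \emph{seed} consists of free generators of $\C(X)$, divided into mutable variables $x_i$ and frozen variables, and of polynomials
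\begin{equation}\label{eq:seed}
P_i=\sum_{a=0}^{k_i}p_{i,a}\prod_jx_j^{\,a[\beta_{ij}]_++(k_i-a)[-\beta_{ij}]_+}.
\end{equation}
The matrix $\beta$ is skew-symmetrizable. For each $i$, the $p_{i,a}$ are monomials in the frozen variables with no common factor. The seed is \emph{ordinary} if all $k_i=1$.

Mutation at $l$ replaces $x_l$ by $x_l'=P_l/x_l$ and keeps $P_l$. In every $P_i$ containing $x_l$, it substitutes $(P_l|_{x_i=0})/x_l'$ for $x_l$ and then clears monomial factors. This is the usual rule for $\beta$ and $p$.

The structure is \emph{regular} if the variables of all seeds lie in $\OO(X)$. It is \emph{complete} if $\OO(X)$ is the intersection, over all seeds, of the rings $\C[x^{\pm1},\text{frozen variables}]$. It is \emph{compatible} if the variables of each seed are log-canonical.

\subsection{From Darboux coordinates to exchange relations}

The idea of reading off a seed from a log-canonical chart goes back to \cite{GSV03}. The interpretation of mutations by blow-ups is that of \cite{GHK}. The next statement shows that, for an open chart, regularity of the mutated variables is automatic.

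\begin{proposition}\label{pr:exchange}
Let $Y$ be a smooth factorial affine Poisson variety. Let $x_i,z_a\in\OO(Y)$ be algebraically independent log-canonical primes with $\OO(Y)[x^{-1}]=\C[x^{\pm1},z]$. Suppose that the divisors $\{z_a=0\}$ are Poisson and the divisors $D_i=\{x_i=0\}$ are not. Put $A_i=\C[x_j^{\pm1}\,(j\ne i),z]$.

Then the elements of $A_i$ vanishing on $D_i$ are the multiples of one irreducible $P_i$, and
$$
\OO(Y)[x_j^{-1}:j\ne i]=A_i[x_i,\,P_i/x_i].
$$
The ratios of the monomials of $P_i$ commute with all coordinates except $x_i$, and not all of them commute with $x_i$.
\end{proposition}

\begin{proof}
Since $Y$ is factorial, it has a nowhere vanishing volume form. Hamiltonian fields of regular functions have regular divergence with respect to it, and zero divergence with respect to $\bigwedge d\log x\wedge\bigwedge d\log z$. So the ratio of these two forms has a Poisson divisor. Hence $\bigwedge dx\wedge\bigwedge dz$ vanishes on $D_i$ to order exactly one.

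Let $Y_i=\operatorname{Spec}\OO(Y)[x_j^{-1}:j\ne i]$. The map $Y_i\to\operatorname{Spec}A_i[x_i]$ is an isomorphism off $x_i=0$. Let $e$ be the codimension of the image of $D_i$ in $\{x_i=0\}$. If $e=0$, the map is an isomorphism at the generic point of $D_i$, and its Jacobian does not vanish there. In general, $e$ local equations of the image become divisible by $x_i$, so the Jacobian vanishes to order at least $e$. Thus $e=1$, which gives $P_i$.

The map now factors through the normal hypersurface $W=\{x_ix_i'=P_i\}$, on which the divisor $x_i=0$ is irreducible. The form $x_i^{-1}\bigwedge dx\wedge\bigwedge dz$ is a volume form on the smooth part of $W$. So $Y_i\to W$ is \'etale at the generic point of $D_i$. Every prime divisor of $W$ is therefore dominated by one of $Y_i$, and $Y_i=W$.

For a coordinate $w\ne x_i$, the derivation $\{\log w,\cdot\}$ preserves $\OO(Y_i)$ and the ideal $(x_i)$. So it preserves $P_iA_i$. It acts diagonally on monomials, so $P_i$ is an eigenvector. If $P_i$ were also an eigenvector of $\{\log x_i,\cdot\}$, this derivation would preserve $\OO(W)$, and $D_i$ would be Poisson.
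\end{proof}

The next lemma allows us to apply this to $X$ with $z=(f,c)$.

\begin{lemma}\label{lm:frozen}
The functions $c$ are prime in $\OO(X)$, and $\OO(X)[x^{-1}]=\C[x^{\pm1},f,c]$.
\end{lemma}

\begin{proof}
Each $c$ is a coordinate on $U$. Its divisor is Poisson, so it contains no $D_i$. It contains no $\{f=0\}$ by Lemma~\ref{lm:pullback}. Hence $c$ is prime.

Fix one of the $f$, say $f_1$, and consider the polynomials in the other coordinates that vanish on $D=\{f_1=0\}$. Since $D$ is Poisson, they form an ideal stable under $H$ and under $\{\log w,\cdot\}$ for all coordinates $w$. Suppose that this ideal is nonzero. Then it contains a common eigenvector $P$. The ratios of its monomials lie in $\Lambda_0$, so we may take $P$ to be a $Q$-semi-invariant polynomial in $f,c$. By Lemma~\ref{lm:pullback}, $P$ vanishes on $\{f_1=0\}\subset\DD$. As $P$ does not involve $f_1$, this contradicts Lemma~\ref{lm:invariants}.

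So $D$ dominates the coordinate hyperplane $f_1=0$, and regular functions on $X$ have no poles along this hyperplane.
\end{proof}

\subsection{The exchange polynomials}

Fix a period with its chosen pair $(v,C)$. Let $O\subset G/\PP_v$ be the union of the $B_+$-orbits of codimension at most one. It is covered by the orbits of the base point under the minimal parabolic subgroups containing $B_+$ and associated with the simple roots $\beta\notin S_v$.

The stabilizer in such a subgroup is generated by $T$, $N_+\cap\PP_v$, and the root subgroup of $-\beta$, which commutes with $N_+\cap\PP_v$. So the stabilizer fixes the line $\C e_1\subset\C^k$ and normalizes the subalgebra $\mathfrak r=\{e_1\otimes\eta:\eta(e_1)=0\}$ of the factor $C$. Hence the line $\C e_1$ is well defined over $O$. Likewise, the subspaces $\Ad_a\mathfrak r$ attached to the points $a\PP_v$, $a\in N_+$, extend to a vector subbundle $\Xi\subset O\times\n_+$.

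Let $D_C$ be the closure of the set of points of $X^\circ$ where $F_v\in O$ and $e_1$ is not cyclic for $M_C$. The relation found below is of the type introduced in \cite{GSVst} and in the earlier work on the double cited there.

\begin{lemma}\label{lm:special}
The set $D_C$ is one of the divisors $D_i$. Up to a monomial factor, its polynomial is
$$
P_C=\sum_{a=0}^kt_a,\qquad t_a=(-1)^a\sigma_a(M)\,\lambda^{-a},
$$
where $\lambda$ is defined in the proof. Each $t_a$ is a constant times a monomial, and $t_a/t_1^a\in K$. The terms $t_0,t_k$ contain no $c$. For $0<a<k$, the term $t_a$ is linear in the function $c$ corresponding to $\sigma_a$ and contains no other $c$.
\end{lemma}

\begin{proof}
The matrices for which $e_1$ is not cyclic are those preserving a hyperplane through $e_1$. They form an irreducible hypersurface. In the variables $(q,p)$ we see that the corresponding hypersurface in $\DD^\circ$ is irreducible as well, and it is $Q^{(v)}$-stable.

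Since $j\ge2$, we can choose the $n_i$ in \eqref{eq:word} so that $M_C$ fixes $\C e_1$. So $D_C$ meets $U_1$. Its components miss $U$ and meet $X^\circ$, so they are among the $D_i$. These are $Z_G$-stable, and Lemma~\ref{lm:pullback} shows that there is only one.

For $k\ge3$ put
$$
\lambda=\frac{\det(e_1,Me_1,\dots,M^{k-2}e_1,Me_2)}{\det(e_1,Me_1,\dots,M^{k-2}e_1,e_2)}.
$$
This is invariant under $N$-conjugation and equals $B_{21}$ for \eqref{eq:Hess}, so it is invertible on $U$. By Lemma~\ref{lm:monodromy}(i), at a generic point of $D_C$ the matrix $M$ is generic among those with noncyclic $e_1$. The first $k-1$ vectors then span an invariant hyperplane that does not contain $e_2$. So $\lambda$ is an eigenvalue of $M$ there.

For $k=2$ put $w=\varpi_1n_1\cdots\varpi_{j-1}e_1$ and $\lambda=\det(Me_1,w)/\det(e_1,w)$. The numerator is invertible on $U_1$, and the denominator is invertible on $U$ by Step 3. Again $\lambda$ is an eigenvalue on $D_C$.

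In both cases the $t_a$ do not depend on the lift $M$, and Lemma~\ref{lm:monodromy}(ii) shows that they are monomials of the stated form. The ratios $t_a/t_1^a$ are class functions. The $t_a$ are finite and nonzero at a generic point of $D_C$, so they do not involve its variable, and their sum vanishes on $D_C$. Being linear in one $c$ with a monomial coefficient, this sum is irreducible up to a monomial factor.
\end{proof}

\begin{lemma}\label{lm:binomial}
If $D_i$ is not one of the $D_C$, then $P_i$ is a binomial containing no $c$.
\end{lemma}

\begin{proof}
Since $D_i$ is not Poisson, it meets $X^\circ$. Fix a period. The map $F_v$ is smooth, so $F_v\in O$ at a generic point of $D_i$, and $e_1$ is cyclic there.

Let $\xi$ be a local section of $\Xi$, evaluated at $F_v$. The gauge transformation $-(1-\hat\gamma_v)^{-1}\hat\gamma_v\xi$ at $v$ is a vector field regular at the generic point of $D_i$. On $U_1$ write $\xi=\Ad_{a_vs_v}(e_1\otimes\eta)$. By \eqref{eq:chart}, the field fixes $\TT_1$ and only multiplies $m_{v^-}$ on the right by $\gamma_v(1+\varepsilon e_1\otimes\eta)$. Thus it multiplies $n_j$ and $M_C$ on the right by $1+\varepsilon e_1\otimes\eta$. By Step 3 it kills all coordinates except the $c$ of this period.

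By \eqref{eq:rankone}, the matrix of derivatives of these $c$ along a local basis of $\Xi$ is invertible at the generic point of $D_i$. So every $\partial/\partial c$ is regular there. Applying it to $P_i/x_i$, we find that $\partial P_i/\partial c$ vanishes on $D_i$. Therefore $\partial P_i/\partial c=0$.

Since $D_i$ is $H$-stable, the ratios $y$ of monomials of $P_i$ are $H$-invariant monomials in $x,f$. A complex linear combination of their logarithms that commutes with $x_i$ is a Casimir. It contains no $\log x_j$, because $D_j$ is not Poisson, so it vanishes by Lemma~\ref{lm:Casimirs}(ii). Hence the ratios generate a lattice of rank one. Up to a monomial factor, $P_i$ is an irreducible polynomial in its generator, and so it has degree one.
\end{proof}

\subsection{Proof of (a)$\Rightarrow$(c)}

Clear monomial factors in all $P_i$. Let $y_i$ be the ratio of two consecutive terms of $P_i$, and let $\beta_{ij}$ be the exponent of $x_j$ in $y_i$. By Proposition~\ref{pr:exchange}, $\varepsilon_i=\{\log y_i,\log x_i\}\ne0$ and
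$$
\varepsilon_i\beta_{ji}=\{\log y_i,\log y_j\}=-\varepsilon_j\beta_{ij}.
$$
Reversing the order of terms where necessary, we put all $\varepsilon_i$ in one open half-plane. Then $\varepsilon_i/\varepsilon_j$ is a positive rational number whenever $\beta_{ij}\ne0$. So $\beta$ is skew-symmetrizable.

The ratios of the extreme terms of the $P_i$ are multiplicatively independent, as their brackets with the $x_j$ show. Rescaling $x,f$ and then $c$, we make all numerical coefficients equal to one. We have obtained a seed \eqref{eq:seed}. It is \emph{good}, by which we mean that it satisfies the hypotheses of Proposition~\ref{pr:exchange} and that its $P_i$ are those given by that proposition.

We check that a mutation of a good seed at $l$ is good. The function $x_l'$ is regular on $X$ and prime in $A_l[x_l,x_l']$. Suppose that it vanished on $D_i$ with $i\ne l$. Then $P_i$ would divide $P_l|_{x_i=0}$. The latter is either a monomial or $P_l$ itself. Both cases are impossible, the second because $y_i$ commutes with $x_l$ and $y_l$ does not. So $x_l'$ is prime in $\OO(X)$.

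Inverting $x_l'$ in $A_l[x_l,x_l']$ gives the Laurent ring of the new seed. Its variables are log-canonical by the last assertion of Proposition~\ref{pr:exchange}. The divisor $x_l'=0$ is not Poisson, since $\{x_l,x_l'\}=\{\log x_l,P_l\}$ is not divisible by $P_l$. Finally, $x_l=(P_l|_{x_i=0})/x_l'$ on $D_i$. So the mutation rule produces the equation of the image of $D_i$ in the new chart.

Thus all seeds are good. The structure is regular and compatible, and $\OO(X)$ lies in all the Laurent rings. Conversely, an element of the initial and the adjacent Laurent rings is regular off $\bigcup D_i$ and at the generic point of each $D_i$, hence on $X$. This proves completeness.

The chart and its divisors were defined by the triples alone. Without periods, the seed is ordinary. \hfill$\square$

\section{Reversing periods and bilinear forms}\label{s:forms}

The field $Z$ of Casimirs of a Darboux torus is generated by monomials. Let $w_1,\dots,w_n$ be complementary monomials. A nonzero Poisson ideal of $Z[w^{\pm1}]$ contains a common eigenvector of the $\{\log w_j,\cdot\}$, and such an eigenvector is a unit. So this ring is \emph{Poisson simple}.

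\subsection{The obstruction}

We study the function field as an extension of its field of Casimirs, as is done for conjugation invariants in \cite{CKPR}. For residue forms and Springer's theorem, see \cite[Ch.~VI]{Lam}.

Let $k\ge3$, $m=\lfloor k/2\rfloor$, and $E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\A_0$ be the sum of $m$ copies of $E$, with a summand $\langle1\rangle$ added for odd $k$. By \emph{invariants} of a form we mean rational invariants under congruence and scaling.

\begin{proposition}\label{pr:obstruction}
Let $Y$ be a smooth irreducible Poisson variety, and let $Y^\circ$ be an open subset whose complement is stable under Hamiltonian flows. Let $\mathcal E$ be a vector bundle of rank $k\ge3$ on $Y^\circ$ with a nondegenerate bilinear form $\A$. Assume the following.
\begin{enumerate}
\item The invariants of $\A$ are Casimirs, and $\A$ defines a smooth map from the frame bundle to the space of forms modulo scalars.
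\item The form $\A$ is symmetric at some point and is isomorphic to $\A_0$ at a point $y_0$.
\item There are functions $\zeta_1,\dots,\zeta_l$, regular at $y_0$, such that $(\A,\zeta)$ is smooth over $y_0$ and every Casimir is algebraic over the field generated by $\zeta$ and the invariants of $\A$.
\end{enumerate}
Then $Y$ has no Darboux torus.
\end{proposition}

\begin{proof}
Suppose that it has one, with $Z$ and $w$ as above, and put $q=\A+\A^{\rm T}$.

\smallskip
{\bf Step 1.} \emph{Over $\C(Y)$, the form $q$ is a scalar multiple of a form $q_0$ defined over $Z$.}

By Poisson simplicity, $\operatorname{Spec}Z[w^{\pm1}]$ maps into $Y^\circ$. The operator $\A^{-1}\A^{\rm T}$ has characteristic polynomial $(\lambda-1)^{k-2m}\chi(\lambda)$ with $\chi\in Z[\lambda]$. Near $\A_0$, the roots of $\chi$ are M\"obius transforms of the eigenvalues of a general small element of $\mathfrak{sp}_{2m}$. Local monodromy permutes these transitively, so $\chi$ is irreducible by (1) and (2).

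Over $Z[w^{\pm1}]$ we have an orthogonal splitting $\mathcal E=\mathcal E_1\oplus\mathcal E_2$, where $\chi$ annihilates $\mathcal E_1$ and $\mathcal E_2$ has rank $k-2m$. The module $\mathcal E_1$ is projective of rank one over the Laurent ring $(Z[\lambda]/\chi)[w^{\pm1}]$, so it has a free generator $e$. Over $\overline Z$ write $e=\sum e_\lambda$, where the $e_\lambda$ generate the eigenlines.

Each $\A(e_\lambda,e_{1/\lambda})$ is a unit, hence a constant times a monomial in $w$. The Galois group permutes these units transitively and fixes $w$, so the monomial $w^a$ is the same for all $\lambda$. All other pairings of the $e_\lambda$ vanish. Using the basis $(\A^{-1}\A^{\rm T})^ie$ of $\mathcal E_1$, we obtain
$$
q\simeq w^aq_1\perp w^bq_2,
$$
where $q_1,q_2$ are defined over $Z$ and $\dim q_2=k-2m$. This completes the step for even $k$.

For odd $k$, the line $\mathcal E_2$ is spanned by the vector $p$ of Pfaffians of $\A-\A^{\rm T}$. Near a symmetric form there are forms with $q$ nondegenerate, $p\ne0$, and $q(p,p)=0$. By (1) and (2), the Casimir $q(p,p)/\det\A$ therefore has a simple zero along a prime divisor $D$ on which $q$ is generically nondegenerate. This divisor is Poisson.

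Multiply the $w_j$ by powers of this Casimir to make them units along $D$. Let $Z_D\subset\C(D)$ be the residue field of $Z$; it consists of Casimirs. The ring $Z_D[w^{\pm1}]$ is Poisson simple, so it embeds in $\C(D)$. Hence the residues $\bar w_j$ are algebraically independent over $Z_D$, and $\C(D)=Z_D(\bar w)$.

The second residue form $\bar w^a\partial q_1\perp\bar w^b\partial q_2$ of $q$ is hyperbolic, because $q$ is nondegenerate along $D$. Here $\partial q_2$ has dimension one, since $q(p,p)$ has a simple zero. So $\partial q_1$ has odd dimension. Taking discriminants, we see that $\bar w^{a+b}$ is a square times an element of $Z_D$. Thus $a\equiv b\pmod 2$, which completes the step.

\smallskip
{\bf Step 2.} \emph{There is no such $q_0$.}

We work over $\Bbbk=\C(u)((t))$. Replace the $i$th summand $E$ of $\A_0$ by
$$
E+\operatorname{diag}\bigl(t\,a_iu_i,\ t^{n_i}b_i/u_i\bigr),\qquad a_i,b_i\in\C^*.
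$$
Here $u_1=u$ and all other $u_i=1$. Further, $n_1=2$, $n_2=2$ if $k$ is even, and all other $n_i=1$. Call the resulting form $\A(t,u)$. Its invariants do not depend on $u$. Put $\zeta(t)=\zeta(y_0)+t\zeta'$ with $\zeta'\in\C^l$.

By (3) and Hensel's lemma, $(\A(t,u),\zeta(t))$ lifts to a $\C(u)[[t]]$-point of the frame bundle. These lifts are Zariski dense in a component of the fiber. As $a_i,b_i,\zeta'$ vary, the congruence orbits of these pairs are dense in the target. So we can choose a lift that lies over any prescribed dense open subset of $Y$.

We choose this subset so that the similarity of Step 1 is defined on it, and so are the monic equations for the entries of $q_0$ provided by (3). At our point these entries are algebraic over $\C((t))$. They are therefore killed by $\partial/\partial u$ and lie in $\C((t))$. Every form of dimension at least three over $\C((t))$ is isotropic. Hence the anisotropic part of $q$ over $\Bbbk$ has dimension at most two.

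But $q$ is similar to the symmetric part of $\A(t,u)$. This is a sum of hyperbolic planes and of $\langle1,u,tu\rangle$ for odd $k$, or $\langle1,u,t,tu\rangle$ for even $k$. Both forms are anisotropic by Springer's theorem, a contradiction.
\end{proof}

\subsection{Proof of (b)$\Rightarrow$(a)}

Let $(v,C)$ belong to a reversing period. Outer automorphisms of $PGL_k$ correspond to bilinear forms modulo scalars, and conjugation corresponds to congruence. The flag $F_v$ and the Levi module $\C^k$ define a bundle $\mathcal E$ on $X^\circ$. Since $\operatorname{Pic}X^\circ=0$, the monodromy $M_C$ is given by a form $\A$ on $\mathcal E$. We verify the hypotheses of Proposition~\ref{pr:obstruction}.

Hypothesis (1) follows from Lemmas~\ref{lm:monodromy} and \ref{lm:Casimirs}. At points with all transports in $T$, the conjugacy classes of the monodromies are determined by the characters $\prod\alpha(d_w)$, the products being taken over the vertices $(w,\alpha)$ of the cycles. These take arbitrary values by Remark~\ref{rm:torus}. So every antidiagonal form occurs, up to congruence and scaling. This gives (2), and we may take the other monodromies to be generic at $y_0$.

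For (3), note that the field of Casimirs is algebraic over its subfield of $Z_G$-invariants. Like every $H$-stable subfield, the latter is generated by $H$-eigenfunctions. By Lemmas~\ref{lm:pullback} and \ref{lm:Casimirs}, a power of such an eigenfunction is an element of $K$ times a Casimir monomial in the $f$.

We take for $\zeta$ a basis of these monomials, together with a maximal independent set of class functions of the other monodromies. The monomials are invertible at $y_0$ and have independent $H$-weights by Lemma~\ref{lm:Casimirs}(ii). Since $H$ preserves the classes of all monodromies, Lemma~\ref{lm:monodromy}(i) shows that $(\A,\zeta)$ is smooth over $y_0$. \hfill$\square$

\begin{proof}[Proof of Corollary~\ref{cor:An}]
Take $Y=Y^\circ=\mathcal A_n$ with the trivial bundle and $l=0$. By \cite{Bo}, the invariants of $\A$ are Casimirs and generic leaves have codimension $\lfloor n/2\rfloor$. So all Casimirs are algebraic over the invariants.

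A covector annihilating both $\mathcal A_n$ and the congruence orbit is a lower triangular $\xi$ with $\A\xi^{\rm T}+\A^{\rm T}\xi=0$. The two terms are upper and lower triangular with the same diagonal, so $\xi=0$. This gives smoothness.

The identity matrix is symmetric. The matrix with all entries above the diagonal equal to $2$ is nondegenerate, and its symmetric part has rank one. For odd $n$ it is therefore congruent to $\A_0$.
\end{proof}

\subsection{Ordinary cluster structures}

It remains to exclude an ordinary structure when periods exist and none is reversing. We use the seed of Sec.~\ref{s:exchange} and the terms $t_a$ of Lemma~\ref{lm:special}.

\begin{lemma}\label{lm:rigid}
A rational Poisson vector field $\theta$ on $X$ with poles only along Poisson divisors kills the nonconstant Casimir $t_1^k/t_k$.
\end{lemma}

\begin{proof}
Let $D_C=D_i$. Let $\mathcal R$ be obtained from $A_i[x_i,x_i']$ by inverting $f,c$ and adjoining the field $Z$ of Casimirs. This removes all Poisson divisors, so $\theta$ preserves $\mathcal R$. Grade $\mathcal R$ by the degree in $x_i$. The component $\theta_0$ of degree zero is again a Poisson derivation. It agrees with $\theta$ on $Z$, because $\theta(Z)\subset Z\subset\mathcal R_0$.

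Each $t_a$ commutes with $\mathcal R_0$, and $\theta_0\log w\in\mathcal R_0$ for every coordinate $w$. Applying $\theta_0$ to the constant $\{\log t_a,\log w\}$, we see that $\kappa_a=\theta_0\log t_a$ is a Casimir.

Since $\theta_0x_i\in\mathcal R_0x_i$ and $\theta_0x_i'\in\mathcal R_0x_i'$, the sum $\sum\kappa_at_a$ is divisible by $\sum t_a$. These are polynomials in $t_1$ over $Z$. The second has degree $k$ and constant term $1$. The first has degree at most $k$ and no constant term. So all $\kappa_a$ vanish.
\end{proof}

Suppose that $X$ has a regular complete compatible ordinary structure. Let $\tilde x_j$ be the variables of one seed, and let $\tilde y_i$ be the ratio of the two terms of its $i$th exchange binomial. By compatibility, $\tilde y_i$ commutes with $\tilde x_j$ for $j\ne i$.

By completeness, a regular Laurent monomial has no negative exponents, so the $\tilde x_j$ are prime. Also, inverting all $\tilde x_j$ with $j\ne i$ in $\OO(X)$ gives $\C[\tilde x_j^{\pm1}][\tilde x_i]$ for frozen $i$. For mutable $i$ it gives $\C[\tilde x_j^{\pm1}][\tilde x_i,\tilde x_i']$, the intersection of two adjacent Laurent rings.

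Hence the Poisson vector field $\theta=\sum a_j\tilde x_j\,\partial/\partial\tilde x_j$, $a_j\in\C$, can have a pole along $\tilde x_i=0$ only if $i$ is mutable and $\theta\tilde y_i\ne0$. If $\tilde y_i$ is a Casimir, this divisor is Poisson. The remaining $\tilde y_i$ are independent modulo Casimir monomials. So we can choose $\theta$ to kill them and to have arbitrary weights on the Casimir monomials. No nonconstant Casimir is killed by all such $\theta$, which contradicts Lemma~\ref{lm:rigid}. Theorem~\ref{th:main} is proved. \hfill$\square$

\section{Concluding remarks}

Proposition~\ref{pr:h} and Lemma~\ref{lm:standard} hold for all triples. So log-canonical coordinates always exist on a generically finite cover of $X$, just as they do for $\mathcal A_n$ in \cite{CS20}. Theorem~\ref{th:main} decides when there is a Darboux torus in $X$ itself. Since condition (b) does not mention mutations, its failure also excludes the other variants of regular complete generalized cluster structures, including those with inverted frozen variables.

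We have not treated surfaces with unmarked holes or with a single marked point. Another open direction is quantization: it would be interesting to compare the quantum versions of our seeds with the algebras of transport matrices defined by quantum Belavin--Drinfeld $R$-matrices.

\begin{thebibliography}{99}

\bibitem{BD} A.~Belavin and V.~Drinfeld, \emph{Triangle equations and simple Lie algebras}, Soviet Sci. Rev. Sect. C: Math. Phys. Rev. {\bf 4} (1984), 93--165.

\bibitem{Bo} A.~Bondal, \emph{A symplectic groupoid of triangular bilinear forms and the braid group}, Izv. Math. {\bf 68} (2004), 659--708.

\bibitem{CS14} L.~Chekhov and M.~Shapiro, \emph{Teichm\"uller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables}, Int. Math. Res. Not. (2014), 2746--2772.

\bibitem{CS20} L.~Chekhov and M.~Shapiro, \emph{Darboux coordinates for symplectic groupoid and cluster algebras}, arXiv:2003.07499.

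\bibitem{CKPR} J.-L.~Colliot-Th\'el\`ene, B.~Kunyavski\u\i, V.~Popov, and Z.~Reichstein, \emph{Is the function field of a reductive Lie algebra purely transcendental over the field of invariants for the adjoint action?}, Compos. Math. {\bf 147} (2011), 428--466.

\bibitem{ES} I.~Eisner and S.~Stella, \emph{Exotic cluster structures on $Sp_{2n}$}, arXiv:2611.22053.

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES {\bf 103} (2006), 1--211.

\bibitem{FR} V.~Fock and A.~Rosly, \emph{Poisson structure on moduli of flat connections on Riemann surfaces and the $r$-matrix}, Amer. Math. Soc. Transl. Ser. 2 {\bf 191} (1999), 67--86.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. {\bf 12} (1999), 335--380.

\bibitem{GSV03} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{Cluster algebras and Poisson geometry}, arXiv:math/0208033.

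\bibitem{GSV12} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{Cluster structures on simple complex Lie groups and Belavin--Drinfeld classification}, arXiv:1101.0015.

\bibitem{GSVpl} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{A plethora of cluster structures on $GL_n$}, arXiv:1902.02902.

\bibitem{GSVst} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{Periodic staircase matrices and generalized cluster structures}, arXiv:1912.00453.

\bibitem{GSVun} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{A unified approach to exotic cluster structures on simple Lie groups}, arXiv:2308.16701.

\bibitem{GSV26} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{A generalized cluster structure on $GL_n$ via birational Poisson maps}, arXiv:2603.12486.

\bibitem{GV} M.~Gekhtman and D.~Voloshyn, \emph{Generalized cluster structures related to Poisson duals of $SL_n$}, arXiv:2312.04859.

\bibitem{GS} A.~Goncharov and L.~Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

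\bibitem{GHK} M.~Gross, P.~Hacking, and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. {\bf 2} (2015), 137--175.

\bibitem{KZ} M.~Kogan and A.~Zelevinsky, \emph{On symplectic leaves and integrable systems in standard complex semisimple Poisson--Lie groups}, Int. Math. Res. Not. (2002), 1685--1702.

\bibitem{Lam} T.~Y.~Lam, \emph{Introduction to Quadratic Forms over Fields}, Amer. Math. Soc., 2005.

\bibitem{LY} J.-H.~Lu and M.~Yakimov, \emph{Group orbits and regular partitions of Poisson manifolds}, Comm. Math. Phys. {\bf 283} (2008), 729--748.

\bibitem{Vo} D.~Voloshyn, \emph{Multiple generalized cluster structures on $D(GL_n)$}, arXiv:2111.01771.

\bibitem{Ya} M.~Yakimov, \emph{Symplectic leaves of complex reductive Poisson--Lie groups}, Duke Math. J. {\bf 112} (2002), 453--509.

\end{thebibliography}

\end{document}
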